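\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,times,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\gm}{{\mathbf G}_m}
\newcommand{\piaone}{\boldsymbol{\pi}^{\aone}}
\newcommand{\K}{{\mathbf K}}
\newcommand{\M}{{\mathbf M}}
\newcommand{\I}{{\mathbf I}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\Y}{{\mathcal Y}}
\renewcommand{\L}{{\mathcal L}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\colim}{\operatorname{colim}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{conjintro}[thmintro]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
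\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title{{\bf Splitting vector bundles of corank one and\\ rational $\aone$-homotopy sheaves}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of a theorem of Asok and Fasel: on a smooth affine $4$-fold over an algebraically closed field of characteristic not $2$, a rank $3$ vector bundle has a trivial rank $1$ summand exactly when its third Chern class vanishes. The original proof rests on a computation of $\piaone_3(\A^3\setminus 0)$. We show that it is enough to know that a single group attached to this sheaf is torsion, and we deduce this from Suslin's $n!$ theorem by counting dimensions. The argument applies without change to rank $d-1$ bundles on $d$-folds for every $d\geq 4$.
\end{abstract}

\setcounter{tocdepth}{1}
\begin{footnotesize}
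\tableofcontents
\end{footnotesize}

\section{Introduction}
Let $X$ be a smooth affine variety of dimension $d$ over an algebraically closed field $k$. Which vector bundles on $X$ have the form $\E'\oplus\O_X$? By a theorem of Serre \cite{Serre58}, all bundles of rank greater than $d$ do. In rank $d$, Murthy \cite{Murthy94} proved that the only obstruction is the top Chern class in $CH^d(X)$. He later raised the corresponding question in rank $d-1$ \cite[p.~173]{Murthy99}, which Asok and Fasel recorded in the following form \cite[Conjecture 1]{AF15}.

\begin{conjintro}[Murthy's splitting conjecture]
A vector bundle $\E$ of rank $d-1$ on $X$ has a trivial rank $1$ summand precisely when $c_{d-1}(\E)\in CH^{d-1}(X)$ is zero.
\end{conjintro}

In characteristic not $2$, Asok and Fasel proved the conjecture for $d=3$ in \cite{AF14b}, and for $d=4$ as the main theorem of \cite{AF15}. The case $d=4$ depends on a description of the sheaf $\piaone_3(\A^3\setminus 0)$ in terms of Hermitian K-theory. Asok, Bachmann and Hopkins \cite{ABH} then treated all $d$ in characteristic $0$, by combining that description with a Freudenthal theorem for ${\mathbb P}^1$-suspension; see also \cite{BH} for related recent work in positive characteristic. Our purpose is to prove the theorem of \cite{AF15} without describing this sheaf. That theorem is the case $d=4$ of the following statement; larger values of $d$ require no additional argument.

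\begin{thmintro}[See Subsection \ref{ss:secondary}]
\label{thmintro:main}
Let $k$ be an algebraically closed field of characteristic not $2$, let $X$ be a smooth affine $k$-variety of dimension $d\geq 4$, and let $\E$ be a vector bundle of rank $d-1$ on $X$. Then $\E\cong\E'\oplus\O_X$ for some $\E'$ if and only if $c_{d-1}(\E)=0$ in $CH^{d-1}(X)$.
\end{thmintro}

Like the earlier proofs, ours starts from Morel's obstruction theory \cite{MField}. Put $n=d-1$. There are two obstructions to splitting $\E$. The first is an Euler class, which is controlled by $c_n(\E)$. The second lies in the group
\[
H^{d}\big(X,\piaone_n(\A^n\setminus 0)(\det\E)\big),
\]
and the difficulty is to show that this group vanishes. It is generated by contributions from the closed points of $X$, each of which is a quotient of the group of $k$-points of the $d$-fold contraction $\piaone_n(\A^n\setminus 0)_{-d}$. The vanishing follows from the next two results, which hold in every characteristic.

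\begin{thmintro}[See Subsection \ref{ss:count}]
\label{thmintro:torsion}
If $k$ is algebraically closed and $n\geq 3$, then $\piaone_n(\A^n\setminus 0)_{-n-1}(k)$ is a torsion group.
\end{thmintro}

\begin{thmintro}[See Subsection \ref{ss:vanishing}]
\label{thmintro:vanishing}
Let $X$ be a smooth affine variety of dimension $d\geq 2$ over an algebraically closed field $k$, and let $\M$ be a strictly $\aone$-invariant sheaf such that $\M_{-d}(k)$ is torsion. Then $H^d(X,\F)=0$ for every Nisnevich sheaf of abelian groups $\F$ on $X$ that is Zariski locally isomorphic to $\M|_X$.
\end{thmintro}

Theorem \ref{thmintro:vanishing} comes from the divisibility of the Jacobian of a curve. Since it asks only for rational information about $\M$, we need no Hermitian K-theory, no geometric Bott periodicity, no homotopy sheaves of $GL_{2n}/Sp_{2n}$, and no suspension theorem. Since it allows an arbitrary twist, we also need not identify the action of $\gm$ on $\piaone_n(\A^n\setminus 0)$.

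\begin{remintro}
The reduction to a vanishing statement in degree $d$, and the use of the divisibility of zero-cycles in this problem, are due to Asok and Fasel \cite{AF14b,AF15}. Our treatment of the Euler class follows theirs. Theorem \ref{thmintro:torsion} can be extracted from the rational description of motivic spheres by Asok, Fasel and Hopkins \cite{AFH}, which is modelled on work of Serre \cite{Serre53}. The idea of splitting $SL_r\to\A^r\setminus 0$ rationally by means of Suslin's matrices is taken from \cite{AFH}; we give a direct proof of the small part that is needed here. Playing Suslin's factorial against a divisibility statement is a familiar method for the cancellation problem \cite{SuslinCancel,FRS,Fasel}. What we believe to be new is Theorem \ref{thmintro:vanishing}, together with the observation that it reduces the second obstruction to a rational question.
\end{remintro}

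\begin{remintro}
We bypass the computation of $\piaone_3(\A^3\setminus 0)$ in \cite{AF15} and do not recover it. That computation also gives information over fields that are not algebraically closed.
\end{remintro}

\subsubsection*{Description of contents}
Section \ref{section:preliminaries} states the foundational results that we use. Section \ref{section:rational} proves Theorem \ref{thmintro:torsion}, and Section \ref{section:top}, which is independent of it, proves Theorem \ref{thmintro:vanishing}. Section \ref{section:splitting} recalls the obstruction theory, treats the Euler class, and deduces Theorem \ref{thmintro:main}. No result of \cite{AF15}, \cite{AFH} or \cite{ABH} is used in the proofs.

\section{Preliminaries and notation}
\label{section:preliminaries}
This section collects standard facts from \cite{MV} and \cite{MField}. Throughout, $k$ is an algebraically closed field and varieties are irreducible. Sheaves and cohomology are taken in the Nisnevich topology unless another is named. A space is a simplicial sheaf on the category of smooth $k$-schemes.

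\subsection{Strictly $\aone$-invariant sheaves and contractions}
\label{ss:sheaves}
A sheaf of abelian groups $\M$ is \emph{strictly $\aone$-invariant} if $H^i(U,\M)\to H^i(U\times\aone,\M)$ is bijective for all $i$ and all smooth $U$. Cohomology with such coefficients is invariant under $\aone$-weak equivalences. These sheaves are closed under kernels, cokernels and extensions \cite[Corollary 6.24]{MField}. They include the homotopy sheaves $\piaone_i(\Y)$, $i\geq 2$, of any pointed space \cite[Theorems 1.9 and 1.16]{MField}, and the sheaves $\K^Q_j$, $\K^M_j$ and $\K^{MW}_j$ of Quillen, Milnor and Milnor--Witt K-theory.

The \emph{contraction} $\M_{-1}$ sends $U$ to the kernel of the restriction map $\M(U\times\gm)\to\M(U\times 1)$, and $\M_{-j}$ denotes the $j$-fold iterate. Contraction is exact on strictly $\aone$-invariant sheaves \cite[Lemma 7.33]{MField}; hence so is $\M\mapsto\M_{-j}(k)$. Cohomology of noetherian schemes commutes with filtered colimits, so $\M_\Q:=\M\otimes\Q$ is again strictly $\aone$-invariant, and $(\M_\Q)_{-j}(k)=\M_{-j}(k)\otimes\Q$. Contraction lowers the index of the K-theory sheaves by one (see, e.g., \cite[Lemma 2.7 and Proposition 2.9]{AF14a}). In particular,
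\begin{equation}
\label{eqn:contractions}
(\K^Q_j)_{-j}(k)=K_0(k)=\Z,\qquad (\K^{MW}_j)_{-j}(k)=GW(k)=\Z.
\end{equation}

For $j\geq 1$, the symbol $(u_1,\ldots,u_j)\mapsto[u_1]\cdots[u_j]$ makes $\K^{MW}_j$ the free strictly $\aone$-invariant sheaf on the pointed sheaf $\gm^{\wedge j}$ \cite[Theorem 3.37]{MField}. In other words,
\[
\M_{-j}(k)=\Hom(\K^{MW}_j,\M).
\]
This group is the reduced $H^0$ of $\gm^{\wedge j}$ with coefficients in $\M$, and the higher cohomology groups of $\gm^{\wedge j}$ vanish \cite[Theorem 6.13]{MField}.

\subsection{Cohomology with supports}
\label{ss:supports}
Let $\M$ be strictly $\aone$-invariant and let $r\geq 1$. From $\A^r/(\A^r\setminus 0)=(\aone/\gm)^{\wedge r}\simeq\Sigma^r_s\gm^{\wedge r}$ we obtain isomorphisms, natural in $\M$,
\begin{equation}
\label{eqn:local}
H^i_{0}(\A^r,\M)\cong
\begin{cases}
\Hom(\K^{MW}_r,\M)&\text{if } i=r,\\
0&\text{otherwise.}
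\end{cases}
\end{equation}
By excision, the same formula holds at any closed point of a smooth $r$-fold, once \'etale coordinates have been chosen there.

More generally, if $y$ is a point of codimension $c$ of a smooth variety $X$, then $H^i_y(X,\M)$ vanishes for $i\neq c$ and is isomorphic to $\M_{-c}(k(y))$ for $i=c$. The coniveau spectral sequence therefore reduces to the Gersten complex, with terms $\bigoplus_{y\in X^{(c)}}H^c_y(X,\M)$, and this complex computes cohomology, with or without supports \cite[Chapter 5]{MField}. The vanishing just stated is Zariski local on $X$, so it also holds for any sheaf $\F$ that is Zariski locally isomorphic to $\M|_X$. Consequently, if $d=\dim X$, there is a surjection
\begin{equation}
\label{eqn:points}
\bigoplus_{x\in X(k)}H^d_x(X,\F)\longrightarrow H^d(X,\F).
\end{equation}

\subsection{Punctured affine spaces and special linear groups}
\label{ss:spheres}
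Let $r\geq 3$, and point $\A^r\setminus 0$ by $e_r=(0,\ldots,0,1)$. This space is $(r-2)$-$\aone$-connected, and
\begin{equation}
\label{eqn:morel}
\piaone_{r-1}(\A^r\setminus 0)=\K^{MW}_r
\end{equation}
by \cite[Theorems 6.38 and 6.40]{MField}. The last column map $p(g)=ge_r$ fits into an $\aone$-fiber sequence
\begin{equation}
\label{eqn:fiber}
SL_{r-1}\longrightarrow SL_r\stackrel{p}{\longrightarrow}\A^r\setminus 0,
\end{equation}
see \cite[\S 5]{Wendt}. Finally, the representability of algebraic K-theory \cite[\S 4, Theorem 3.13]{MV} gives
\begin{equation}
\label{eqn:stable}
\colim_r\piaone_i(SL_r)=\K^Q_{i+1}\qquad(i\geq 1).
\end{equation}
An account of these facts can be found in \cite[\S\S 2--3]{AF14a}.

\section{Rational homotopy sheaves of punctured affine spaces}
\label{section:rational}
In this section we prove Theorem \ref{thmintro:torsion}. Suslin's theorem lifts a power map of $\A^r\setminus 0$ to $SL_r$. We first check that power maps are rational equivalences. The long exact sequence of \eqref{eqn:fiber} then breaks up rationally into short exact sequences, and the theorem follows by counting dimensions.

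\subsection{Power maps}
For $m\geq 1$, let $\psi_m$ be the pointed self-map of $\A^r\setminus 0$ given by
\[
\psi_m(x_1,\ldots,x_r)=(x_1,\ldots,x_{r-1},x_r^m).
\]

\begin{lem}
\label{lem:power}
If $r\geq 3$, then $\psi_m$ induces an automorphism of $\piaone_i(\A^r\setminus 0)_\Q$ for every $i\geq 2$.
\end{lem}

\begin{proof}
We begin with cohomology. The formula for $\psi_m$ defines a self-map of the pair $(\A^r,\A^r\setminus 0)$, which acts on $\Sigma^r_s\gm^{\wedge r}$ by the $m$-th power on the last factor. In Milnor--Witt K-theory one has
\[
[u^m]=\sum_{j=0}^{m-1}\langle(-1)^j\rangle\,[u]
\]
by \cite[Lemma 3.14]{MField}, and this equals $m[u]$ because $-1$ is a square in $k$. Thus $\psi_m$ acts on the groups \eqref{eqn:local} as multiplication by $m$. It acts as the identity on $H^*(\A^r,\M)=\M(k)$. By the long exact sequence of the pair, $\psi_m^*$ is bijective on $H^*(\A^r\setminus 0,\M)$ whenever $\M$ is a strictly $\aone$-invariant sheaf of $\Q$-vector spaces.

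Now apply $\aone$-localization and a mapping cylinder to replace $\psi_m$ by an inclusion $\Y\subset\Y'$ of $\aone$-local spaces. Their stalks are simply connected, since $r\geq 3$. Their relative homotopy sheaves are strictly $\aone$-invariant, by the long exact sequence of the pair. If the lemma fails, there is a least $q\geq 2$ such that
\[
\M:=\boldsymbol{\pi}_q(\Y',\Y)_\Q\neq 0.
\]
Apply the classical relative Hurewicz theorem to the rationalizations of the stalks. It shows that the homology sheaves of the relative chain complex $C_*(\Y',\Y;\Q)$ vanish in degrees less than $q$, and that the Hurewicz map identifies $\M$ with the homology sheaf in degree $q$. Hence
\[
H^q(\Y',\Y;\M)=\Hom(\M,\M)\neq 0.
\]
This contradicts the first paragraph.
\end{proof}

\subsection{A rational splitting}
We use the following elementary theorem about matrices.

\begin{thm}[Suslin {\cite{SuslinFree}}; see also {\cite[Chapter III, \S 4]{Lam}}]
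\label{thm:suslin}
If elements $a_1,\ldots,a_r$ generate the unit ideal of a commutative ring $R$, then $(a_1,\ldots,a_{r-1},a_r^{(r-1)!})$ is the last column of a matrix in $GL_r(R)$.
\end{thm}

\begin{prop}
\label{prop:ses}
For $r\geq 3$ and $i\geq 2$, the sequence
\[
0\longrightarrow\piaone_i(SL_{r-1})_\Q\longrightarrow\piaone_i(SL_r)_\Q\stackrel{p_*}{\longrightarrow}\piaone_i(\A^r\setminus 0)_\Q\longrightarrow 0
\]
is exact.
\end{prop}

\begin{proof}
Let $Q\subset\A^{2r}$ be the quadric $\sum x_jy_j=1$, pointed by $q_0=(e_r,e_r)$. The projection $\rho:Q\to\A^r\setminus 0$, $(x,y)\mapsto x$, is a Zariski locally trivial bundle of affine spaces, hence an $\aone$-weak equivalence. Theorem \ref{thm:suslin}, applied to the coordinate ring of $Q$, gives a morphism $s:Q\to GL_r$ whose last column is $\psi_{(r-1)!}\circ\rho$. After dividing the first column by the determinant, we may assume that $s$ lands in $SL_r$. The matrix $s(q_0)$ fixes $e_r$, so replacing $s$ by $s\cdot s(q_0)^{-1}$ makes $s$ pointed and does not change its last column.

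Thus $p\circ s=\psi_{(r-1)!}\circ\rho$. By Lemma \ref{lem:power}, $p_*$ is rationally surjective in every degree $\geq 2$. The long exact sequence of \eqref{eqn:fiber} now gives the result.
\end{proof}

\subsection{A dimension count}
\label{ss:count}

\begin{proof}[Proof of Theorem \ref{thmintro:torsion}]
For a pointed space $\Y$, set
\[
V(\Y):=\piaone_n(\Y)_{-n-1}(k)\otimes\Q.
\]
Proposition \ref{prop:ses} and the exactness of contraction give exact sequences of $\Q$-vector spaces
\[
0\longrightarrow V(SL_{r-1})\longrightarrow V(SL_r)\longrightarrow V(\A^r\setminus 0)\longrightarrow 0\qquad(r\geq 3).
\]
The spaces $V(SL_r)$ therefore form an increasing chain. By \eqref{eqn:stable} and \eqref{eqn:contractions}, their union has dimension $1$. By \eqref{eqn:morel} and \eqref{eqn:contractions}, the quotient
\[
V(SL_{n+1})/V(SL_n)=V(\A^{n+1}\setminus 0)
\]
also has dimension $1$. Hence $V(SL_n)=0$. Since $n\geq 3$, the space $V(\A^n\setminus 0)$ is a quotient of $V(SL_n)$, so it vanishes too.
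\end{proof}

\section{Affine curves and cohomology in top degree}
\label{section:top}
In this section we prove Theorem \ref{thmintro:vanishing}. By \eqref{eqn:local}, every class supported at a closed point is the image of one universal class with coefficients in $\K^{MW}_d$. We show that the universal class becomes divisible when its support is enlarged to an affine curve. We then choose the curve so that the twist is trivial in a neighborhood of it.

\subsection{Classes supported on a curve}

\begin{lem}
\label{lem:curve}
Let $U$ be a smooth variety of dimension $d$, and let $C\subset U$ be an integral closed curve that is affine. Then $H^d_C(U,\K^{MW}_d)$ is divisible.
\end{lem}

\begin{proof}
The morphism $\K^{MW}_d\to\K^M_d$ induces a map of Gersten complexes with supports in $C$. These complexes lie in degrees $d-1$ and $d$, and the map has the form
\[
\begin{array}{ccc}
K^{MW}_1(k(C))&\longrightarrow&\bigoplus_{x\in C(k)}GW(k)\\[2pt]
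\big\downarrow&&\big\downarrow\\[2pt]
k(C)^\times&\stackrel{\mathrm{div}}{\longrightarrow}&\bigoplus_{x\in C(k)}\Z.
\end{array}
\]
The left vertical map is surjective and the right one is bijective. Hence $H^d_C(U,\K^{MW}_d)\cong CH_0(C)$.

Let $\widetilde C$ be the normalization of $C$, and let $\overline C$ be its smooth completion. Both maps
\[
\operatorname{Pic}^0(\overline C)\longrightarrow CH_0(\widetilde C)\longrightarrow CH_0(C)
\]
are surjective. For the first, the degree of a divisor can be corrected at a point of the nonempty set $\overline C\setminus\widetilde C$. For the second, every closed point of $C$ lifts to a point of $\widetilde C$ with the same residue field. Finally, $\operatorname{Pic}^0(\overline C)$ is the group of $k$-points of an abelian variety, so it is divisible.
\end{proof}

\subsection{The vanishing theorem}
\label{ss:vanishing}

\begin{proof}[Proof of Theorem \ref{thmintro:vanishing}]
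By \eqref{eqn:points}, it suffices to show that $H^d_x(X,\F)\to H^d(X,\F)$ is zero for each closed point $x$. Choose an open neighborhood $U$ of $x$ and an isomorphism $\F|_U\cong\M|_U$.

Since $X$ is affine, there is a function $f\in\O(X)$ with $f(x)=0$ and $f=1$ on $X\setminus U$. Its zero locus has dimension at least $d-1\geq 1$ at $x$, so it contains an integral curve $C$ that passes through $x$ and is closed in $X$. This curve is affine and lies in $U$. By excision, the map under consideration factors as
\[
H^d_x(X,\F)\cong H^d_x(U,\M)\stackrel{\iota}{\longrightarrow}H^d_C(U,\M)\cong H^d_C(X,\F)\longrightarrow H^d(X,\F),
\]
where $\iota$ denotes enlargement of supports. We show that $\iota=0$.

By \eqref{eqn:local}, there is an isomorphism $H^d_x(U,\mathbf N)\cong\Hom(\K^{MW}_d,\mathbf N)$, natural in the strictly $\aone$-invariant sheaf $\mathbf N$. Let $\theta\in H^d_x(U,\K^{MW}_d)$ correspond to the identity. Every element of $H^d_x(U,\M)$ is then of the form $a_*\theta$ with
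\[
a\in\Hom(\K^{MW}_d,\M)=\M_{-d}(k).
\]
By hypothesis, $ma=0$ for some $m\geq 1$. By Lemma \ref{lem:curve}, $\iota(\theta)=m\theta'$ for some $\theta'\in H^d_C(U,\K^{MW}_d)$. Therefore
\[
\iota(a_*\theta)=a_*(m\theta')=(ma)_*\theta'=0.\qedhere
\]
\end{proof}

\section{The obstructions to splitting}
\label{section:splitting}
In this section we prove Theorem \ref{thmintro:main}. After stating what we need from obstruction theory, we treat the two obstructions in turn.

\subsection{Morel's obstruction theory}
Let $\E$ be a vector bundle of rank $n\geq 3$ on a smooth variety $X$, and put $\L=\det\E$. When $X$ is affine, rank $r$ bundles on $X$ are classified by $\aone$-homotopy classes of maps $X\to BGL_r$ \cite[Theorem 8.1]{MField}, \cite[Theorem 1]{AHW}. Splitting $\E$ then amounts to lifting its classifying map in the $\aone$-fiber sequence \cite[Proposition 8.11]{MField}
\[
\A^n\setminus 0\longrightarrow BGL_{n-1}\longrightarrow BGL_n.
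\]
The sheaf $\piaone_1(BGL_n)=\gm$ acts on the homotopy sheaves of the fiber. For a sheaf $\M$ with a $\gm$-action, write $\M(\L)$ for its twist by the $\gm$-torsor of $\L$. It is a sheaf on $X$, isomorphic to $\M$ over any open set on which $\L$ is trivial. In view of \eqref{eqn:morel}, the Moore--Postnikov tower of the fiber sequence gives the following statement.

\begin{thm}[Morel {\cite[Theorem 8.14, Remark 8.15 and Appendix B]{MField}}]
\label{thm:obstruction}
There is a class $e(\E)\in H^n(X,\K^{MW}_n(\L))$ with the following properties.
\begin{enumerate}[i)]
\item It is compatible with pullback, and it vanishes if $\E$ has a trivial rank $1$ summand.
\item If $X$ is affine, $e(\E)=0$, and $H^{i+1}(X,\piaone_i(\A^n\setminus 0)(\L))=0$ for all $i\geq n$, then $\E$ has a trivial rank $1$ summand.
\end{enumerate}
\end{thm}

\subsection{The primary obstruction}
The next result is due to Asok and Fasel \cite[\S 5]{AF14b}, \cite[\S 6.3]{AF15}. We include a proof along the same lines.

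\begin{prop}
\label{prop:primary}
Suppose that $\operatorname{char}k\neq 2$, that $X$ is a smooth affine variety of dimension $d=n+1\geq 4$, and that $\E$ has rank $n$. If $c_n(\E)=0$, then $e(\E)=0$.
\end{prop}

\begin{proof}
Let $\I^j$ be the unramified sheaf of $j$-th powers of the fundamental ideal of the Witt ring. By \cite[Th\'eor\`eme 5.3]{MPuissances}, there is an exact sequence
\[
0\longrightarrow\I^{d}\longrightarrow\K^{MW}_n\longrightarrow\K^M_n\longrightarrow 0.
\]
The endomorphism sheaf of $\K^{MW}_n$ is $\K^{MW}_0$. Thus $\gm$ acts through units of $\K^{MW}_0$, and these have rank $1$ because $\gm$ is connected. The action therefore preserves $\I^d$, and it is trivial on $\K^M_n$ and on $\I^d/\I^{d+1}$.

The function field of a connected \'etale $X$-scheme is a $C_d$ field, by the Tsen--Lang theorem. Its $(d+1)$-fold Pfister forms are therefore isotropic, hence hyperbolic. So $\I^{d+1}|_X=0$, and $\I^d(\L)=(\I^d/\I^{d+1})|_X$. Let $\mathcal H^q$ be the sheaf associated with $U\mapsto H^q_{\text{\'et}}(U,\Z/2)$. The Milnor conjectures \cite{Voevodsky,OVV} identify $\I^d/\I^{d+1}$ with $\mathcal H^d$; see \cite{MMilnor} for the statement about sheaves. Using Bloch's formula $H^n(X,\K^M_n)=CH^n(X)$, we obtain an exact sequence
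\begin{equation}
\label{eqn:chowwitt}
H^{d-1}(X,\mathcal H^d)\longrightarrow H^n(X,\K^{MW}_n(\L))\longrightarrow CH^n(X).
\end{equation}

We claim that the first group is zero. An affine $d$-fold over $k$ has \'etale cohomological dimension at most $d$ \cite[Theorem VI.7.2]{Milne}, and $X$ has Nisnevich cohomological dimension at most $d$. In the Leray spectral sequence
\[
E_2^{p,q}=H^p(X,\mathcal H^q)\Longrightarrow H^{p+q}_{\text{\'et}}(X,\Z/2),
\]
the terms with $q>d$ or $p>d$ therefore vanish. No nonzero differential enters or leaves the position $(d-1,d)$. Hence $H^{d-1}(X,\mathcal H^d)$ is a subquotient of $H^{2d-1}_{\text{\'et}}(X,\Z/2)$, which is zero because $2d-1>d$.

It remains to show that the image $\bar e$ of $e(\E)$ in $CH^n(X)$ is zero. Let $W\to X$ be the scheme of pairs $(v,\lambda)\in\E\oplus\E^\vee$ with $\lambda(v)=1$. The pullback of $\E$ to $W$ has a trivial rank $1$ summand, so $\bar e$ maps to zero in $CH^n(W)$. On the other hand, $W$ is an affine bundle over the complement of the zero section of $\E$. Homotopy invariance and the localization sequence for Chow groups give
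\[
CH^n(W)=CH^n(X)/\Z\, c_n(\E).
\]
Since $c_n(\E)=0$, we get $\bar e=0$, and then $e(\E)=0$ by \eqref{eqn:chowwitt}.
\end{proof}

\subsection{The secondary obstruction}
\label{ss:secondary}

\begin{proof}[Proof of Theorem \ref{thmintro:main}]
Put $n=d-1\geq 3$. If $\E\cong\E'\oplus\O_X$, then $c_n(\E)=0$ by the Whitney sum formula.

Conversely, suppose that $c_n(\E)=0$. Then $e(\E)=0$ by Proposition \ref{prop:primary}. Let $\M=\piaone_n(\A^n\setminus 0)$. The group $\M_{-d}(k)$ is torsion by Theorem \ref{thmintro:torsion}, so Theorem \ref{thmintro:vanishing} gives
\[
H^{n+1}(X,\M(\L))=0.
\]
For $i>n$, the group $H^{i+1}(X,\piaone_i(\A^n\setminus 0)(\L))$ vanishes because $i+1>\dim X$. By Theorem \ref{thm:obstruction}, $\E$ has a trivial rank $1$ summand.
\end{proof}

\begin{rem}
The assumption on the characteristic was used only in Proposition \ref{prop:primary}. Thus, over any algebraically closed field and for $d\geq 4$, a rank $d-1$ bundle on a smooth affine $d$-fold has a trivial rank $1$ summand if and only if its Euler class vanishes.
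\end{rem}

\end{document}
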